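\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{example}[definition]{Example}
\newtheorem{remark}[definition]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\e}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dab}{d_{\rm ab}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
\title{Subelliptic heat equations are observed along abnormal extremals}
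\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On a compact Riemannian manifold, the heat equation can be observed from any non-empty open set, in any time $T$, at cost $e^{C/T}$. We identify the geometric condition which governs this property for sub-Laplacians with analytic coefficients: every characteristic covector must be joined to the observation set by an abnormal extremal. Up to replacing the set by its closure, this condition is necessary for all analytic H\"ormander vector fields. It is sufficient when the characteristic cone is regular, and it then gives the Lebeau--Robbiano spectral inequality with the elliptic exponent.

\smallskip

If the cone is symplectic at one covector away from the observation set, we show that observability fails in small time. This applies to all analytic contact manifolds and all analytic distributions of rank two. In the opposite direction, we exhibit invariant sub-Laplacians of every step on nilmanifolds whose heat equation is observable from every open set in every time.
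\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Setting}

We work on a compact connected real-analytic manifold $M$ of dimension $n$, without boundary, carrying an analytic volume $\mu$. Let $X_1,\dots,X_m$ be analytic vector fields satisfying H\"ormander's condition. Their \emph{step} is the least $r$ such that their brackets of length at most $r$ span every tangent space. We set
\[
\mathcal D={\rm Span}(X_1,\dots,X_m),\qquad L=\sum_{j=1}^mX_j^*X_j .
\]
The norms of $L^2(M,\mu)$ and $L^2(\omega,\mu)$ are written $\|\cdot\|$ and $\|\cdot\|_\omega$. The sum of the eigenspaces of $L$ with eigenvalue at most $\lambda$ is written $E_\lambda$.

\begin{definition}
For $T>0$ and $\omega\subset M$ measurable, the cost $C_T(\omega)\in(0,+\infty]$ is the best constant in
\[
\|e^{-TL}u\|\leq C_T(\omega)\Big(\int_0^T\|e^{-tL}u\|_\omega^2\,dt\Big)^{1/2},\qquad u\in L^2(M).
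\]
The heat equation $\partial_tu+Lu=0$ is observable on $\omega$ in time $T$ if $C_T(\omega)<\infty$. The infimum of such times is denoted by $T_{\min}(\omega)$.
\end{definition}

By duality, observability is equivalent to null controllability from $\omega$. When $L$ is elliptic, every non-empty open set satisfies the spectral inequality of \cite{LR95,JL99},
\begin{equation}\label{e:LR}
\|u\|\leq e^{C\sqrt\lambda}\,\|u\|_\omega\qquad\text{for all }\lambda\geq1,\ u\in E_\lambda .
\end{equation}
For any non-negative self-adjoint operator, \eqref{e:LR} implies (see \cite{Mil10})
\begin{equation}\label{e:cost}
C_T(\omega)\leq e^{C/T}\qquad\text{for all }0<T\leq1 .
\end{equation}

For $-\partial_x^2-x^{2\gamma}\partial_y^2$ observed on a strip away from $x=0$, Beauchard, Cannarsa and Guglielmi \cite{BCG14} found that $0<T_{\min}<\infty$ in step $2$, and that $T_{\min}=\infty$ in higher step. They raised the problem of relating null controllability to the step for general H\"ormander operators. The absence of a general geometric theory is also pointed out in \cite{Let21,Van25}. We show that, for analytic coefficients, the relevant object is not the step but the family of abnormal extremals.

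\subsection{Abnormal extremals}\label{s:abn}

Let $\pi:T^*M\to M$ be the projection and $\sigma=d\xi\wedge dx$. We write $\vec f=\partial_\xi f\cdot\partial_x-\partial_xf\cdot\partial_\xi$ and $\{f,g\}=\vec fg$. Set
\[
p_j(x,\xi)=\langle\xi,X_j(x)\rangle,\qquad p=(p_1,\dots,p_m),\qquad g^*=\sum_jp_j^2,\qquad \Sigma=\{g^*=0,\ \xi\neq0\}.
\]
An \emph{abnormal extremal} is a Lipschitz curve $\rho:[0,\ell]\to\Sigma$ such that $\dot\rho=\sum_ju_j\vec p_j(\rho)$ for some measurable $u$ with $|u|\leq1$. We call $\ell$ its duration. For $\rho\in\Sigma$ and $\omega\subset M$, let $\dab(\rho,\omega)\in[0,+\infty]$ be the infimum of the durations of the abnormal extremals going from $\rho$ to $\pi^{-1}(\omega)$.

\begin{definition}
The set $\omega$ satisfies the abnormal control condition {\rm(ACC)} if $\dab(\rho,\omega)<\infty$ for every $\rho\in\Sigma$.
\end{definition}

\begin{definition}
A covector $\rho\in\Sigma$ is \emph{regular} if, near $\rho$, the cone $\Sigma$ is a submanifold of codimension $d={\rm rank}\,dp(\rho)$ on which the Goh matrix $(\{p_i,p_j\})_{i,j}$ has constant rank. It is \emph{symplectic} if moreover this rank equals $d$. We say that $\Sigma$ is regular if all its points are.
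\end{definition}

Near a regular covector, the $\vec p_j$ span the symplectic orthogonal $(T\Sigma)^\sigma$. Hence the kernel $T\Sigma\cap(T\Sigma)^\sigma$ of $\sigma|_\Sigma$ has constant dimension. Up to parametrization, abnormal extremals are the curves tangent to this kernel, which is trivial exactly at symplectic covectors.

If $\mathcal D$ has constant rank $d$, then $\Sigma$ is a submanifold of codimension $d={\rm rank}\,dp$. In that case only the condition on the Goh matrix has to be checked.

\subsection{Main results}

Our first result is an analogue, for subelliptic heat equations, of the theorem of Bardos, Lebeau and Rauch \cite{BLR92} on waves.

\begin{theorem}\label{t:main}
Let $\omega\subset M$ be a non-empty open set.
\begin{enumerate}
\item[{\rm(i)}] If $\Sigma$ is regular and $\omega$ satisfies {\rm(ACC)}, then \eqref{e:LR} and \eqref{e:cost} hold. In particular $T_{\min}(\omega)=0$.
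\item[{\rm(ii)}] With no assumption on $\Sigma$, every $\rho\in\Sigma$ satisfies
\[
\liminf_{T\to0}\ T\log C_T(\omega)\geq\tfrac14\,\dab(\rho,\overline\omega)^2 .
\]
In particular, each of \eqref{e:LR} and \eqref{e:cost} implies that $\overline\omega$ satisfies {\rm(ACC)}.
\end{enumerate}
\end{theorem}

Abnormal extremals through a symplectic covector are constant, and the obstruction is then stronger.

\begin{theorem}\label{t:sympl}
Let $\omega\subset M$ be measurable. If there is a symplectic covector above an interior point of $M\setminus\omega$, then $T_{\min}(\omega)>0$.
\end{theorem}

Together, the two theorems decide whether heat can hide near a given point.

\begin{corollary}\label{c:dicho}
Assume that $\mathcal D$ has constant rank and that $\Sigma$ is regular. For $q\in M$, the following are equivalent:
\begin{enumerate}
\item[{\rm(a)}] $T_{\min}(\omega)>0$ for every open set $\omega$ with $q\notin\overline\omega$;
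\item[{\rm(b)}] there is a symplectic covector above $q$.
\end{enumerate}
\end{corollary}

\begin{example}
If $\mathcal D$ is a contact distribution, all covectors of $\Sigma$ are symplectic. If $\mathcal D$ has constant rank $2<n$ (Martinet, Engel, Cartan, \dots), there are symplectic covectors above the dense open set where $\mathcal D$ is not involutive. In both cases, $T_{\min}(\omega)>0$ whenever $\omega$ is not dense, for every analytic metric and volume.
\end{example}

\begin{example}
If $\mathcal D$ has rank $3$ and step $2$, the Goh matrix has rank $2$ on $\Sigma$. So $\Sigma$ is regular and nowhere symplectic, and $T_{\min}=0$ for the complement of a small closed ball. The same holds for quasi-contact distributions, where {\rm(ACC)} says that every characteristic curve meets $\omega$. On a compact quotient of the free Carnot group of rank $3$ and step $2$, {\rm(ACC)} says that every horizontal line meets $\omega$.
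\end{example}

Regularity of $\Sigma$ forces the step to be at most $2$ (see Section \ref{s:suff}). Our last result shows that abnormal extremals can carry observability in any step. Thus the step alone is no obstruction, even among invariant structures.

\begin{theorem}\label{t:step}
For every $r\geq2$, there is a compact nilmanifold, with its Haar measure and left-invariant vector fields of step $r$, on which \eqref{e:LR} and \eqref{e:cost} hold for every non-empty open set $\omega$.
\end{theorem}

\begin{remark}
We do not treat the grazing case, where $\overline\omega$ satisfies {\rm(ACC)} but $\omega$ does not. We do not prove that {\rm(ACC)} is sufficient for arbitrary singular cones. Nor do we claim that it is necessary for $T_{\min}(\omega)=0$ when no bound is imposed on the cost.
\end{remark}

\subsection{Ideas of the proof}

The starting point is the idea used by Letrouit \cite{Let23} for the wave equation. A normal geodesic whose covector is close to $\Sigma$ spirals quickly and makes little progress, so a Gaussian beam carried by it stays hidden for a long time. As remarked in \cite{Let23}, such a geodesic may still drift along a singular curve, through the kernel of the Goh matrix. For the heat equation, this drift turns out to be what matters. We borrow the idea, but use none of the statements of \cite{Let23}.

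A beam of frequency $1/h$ centred on $\Sigma$ is damped at rate $O(1/h)$. To contradict observability, we must therefore localize it with exponential accuracy. We express the spiraling by a function $F$ on phase space which varies slowly along geodesics close to $\Sigma$, and we use $F$ as an exponential weight in an energy estimate for exact solutions. This gives Theorem \ref{t:main}(ii). At a symplectic covector, $F$ is a function of the centre of the spiral, and we get Theorem \ref{t:sympl}.

The same estimate proves Theorem \ref{t:main}(i). We now take for $F$ the momentum conjugate to the drift, and switch the weight on during a time $\lambda^{-1/2}$. This shows that elements of $E_\lambda$ extend holomorphically along abnormal extremals, microlocally, with growth $e^{C\sqrt\lambda}$. Smallness therefore propagates along these curves.

\subsection{Comments on the existing literature}

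\paragraph{Model operators.} Minimal times are known in many configurations for Baouendi--Grushin operators \cite{BCG14,Koe17,BDE20,DK20,DKR23}, for the Grushin sphere \cite{Tam22} and for the Heisenberg group \cite{BC17}. These works rely on separation of variables. Vanlaere \cite{Van25} treats surfaces on which variables separate near the singular set. The minimal time on almost-Riemannian surfaces is the subject of the recent preprint of Boulard, Hayat and Tr\'elat \cite{BHT26}, and we claim no novelty for the case $n=2$ of Theorem \ref{t:sympl}.

\paragraph{General sub-Laplacians.} For analytic fields of step $r$, Laurent and L\'eautaud \cite{LL22} proved the tunneling estimate $\|u\|\leq Ce^{C\lambda^{r/2}}\|u\|_\omega$ for eigenfunctions, for every non-empty open set. They also obtained quantitative approximate controllability. For $r\geq2$, this exponent is too large for the Lebeau--Robbiano method. Theorem \ref{t:main} says when it can be lowered to $1/2$. Part (ii) is an abnormal version of Miller's lower bound \cite{Mil04}, which involves the Riemannian distance to $\omega$.

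\paragraph{Origin of the tools.} Exponential weights in phase space, and the associated complex deformations, come from Sj\"ostrand \cite{Sjo82} and Helffer--Sj\"ostrand \cite{HS86}. Proposition \ref{p:garding} is a version, for locally analytic coefficients, of the estimates in \cite[Chapter 3]{Mar02}. Propagation of analytic regularity inside characteristic sets is classical, as is its proof by subharmonicity \cite{Sjo82,HS82}. Abnormal extremals also carry singularities of subelliptic waves \cite{Mel86,Let22}. Our treatment of low frequencies is a variant of the Holmgren-type arguments of \cite{Bon69,Leb92,LL22}.

\subsection{Organization of the paper}

Section \ref{s:energy} contains the weighted energy estimate, and Section \ref{s:weights} constructs the weights. The main results are proved in Section \ref{s:proofs}. Appendix \ref{a:low} deals with low frequencies.

\section{Gaussian beams and weighted energy}\label{s:energy}

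In this section, neither H\"ormander's condition nor the compactness of $M$ is needed. The functions $u,v$ are smooth and compactly supported, and $h>0$ is small.

\subsection{Gaussian beams}

Fix an analytic chart $U\subset M$, identified with an open subset of $\R^n$, in which $d\mu=\m^2dy$. Fix a compact set $K\subset T^*U$. Choose $\theta\in C_c^\infty(T^*U;[0,1])$ equal to $1$ near $K$, and $\chi\in C_c^\infty(U;[0,1])$ equal to $1$ near $\pi(\supp\theta)$. The FBI transform
\[
\mathcal Tf(x,\xi)=c_nh^{-3n/4}\int e^{i(x-y)\cdot\xi/h-|x-y|^2/2h}f(y)\,dy,\qquad c_n=2^{-n/2}\pi^{-3n/4},
\]
is an isometry from $L^2(\R^n)$ into $L^2(\R^{2n})$. We set $Su=\mathcal T(\chi\m u)$, so that $\|Su\|_{L^2}=\|\chi u\|$.

A \emph{beam centred at} $\rho_0=(x_0,\xi_0)$ is a function $v=h^{-n/4}be^{i\varphi/h}$ with the following properties. The amplitude $b$ is a polynomial in $h$ with coefficients in $C_c^\infty(M)$, and $\varphi$ is smooth. Both are analytic near $x_0$, and
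\[
\varphi(x_0)=0,\qquad d\varphi(x_0)=\xi_0,\qquad \Im\varphi\geq c\,{\rm dist}(\cdot,x_0)^2\ \text{ on }\supp b,
\]
for some Riemannian distance. This notion does not depend on coordinates. For $\rho\in\supp\theta$ we have $Su(\rho)=\langle u,e_\rho\rangle$, where $h^{n/2}e_\rho$ is a beam centred at $\rho$.

\begin{lemma}\label{l:beam}
Let $v$ be a beam centred at $\rho_0$, with $\chi=1$ near $x_0$. For every neighborhood $\V$ of $\rho_0$, there are $C,c>0$ such that
\[
\|v\|^2-\int_\V|Sv|^2\leq Ce^{-c/h}.
\]
The constants are locally uniform when $\rho_0,b,\varphi$ depend analytically on parameters.
\end{lemma}

\begin{proof}
The term $\int(1-\chi^2)|v|^2d\mu$ is exponentially small, and integrations by parts give $\|Sv\|_{L^1}\leq Ch^{-C}$. So it is enough to prove $|Sv(x,\xi)|\leq Ce^{-c/h}$ when $|x-x_0|\geq\delta$ or $|\xi-\xi_0|\geq\delta$.

In the first case, $\Im\varphi(y)+|x-y|^2/2\geq c$ on the support of the integrand. In the second case, move the contour by
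\[
y\mapsto y+i\e\zeta(y)\frac{\xi_0-\xi}{|\xi_0-\xi|}.
\]
Here $\zeta$ is a cutoff equal to $1$ near $x_0$, supported where the integrand is analytic and $|\nabla\varphi-\xi_0|\leq\delta/2$. The real part of the exponent becomes at most $(-\Im\varphi(y)-\e\zeta\delta/2+C\e^2\zeta^2)/h$. For small $\e$, this is at most $-c/h$.
\end{proof}

\subsection{The weighted energy estimate}

For a real function $\psi\in C^\infty(\R^{2n})$ supported in $K$, define
\[
\E_\psi(u,v)=\int(1-\chi^2)u\bar v\,d\mu+\int e^{2\psi/h}Su\,\overline{Sv},\qquad \E_\psi(u)=\E_\psi(u,u),
\]
and
\[
\iota_\psi(\rho)=\rho-\nabla\psi(\rho)-i\vec\psi(\rho)\in\C^{2n}.
\]
Note that $\E_0(u)=\|u\|^2$, and that $\|u\|_\omega^2\leq\E_\psi(u)$ if $\omega\cap U=\emptyset$. Analytic functions are tacitly extended to the complex domain.

We identify $(x,\xi)$ with $z=x-i\xi\in\C^n$. Then $\mathcal Tf=e^{-|\xi|^2/2h}Bf$, where
\[
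Bf(z)=c_nh^{-3n/4}\int e^{-(z-y)^2/2h}f(y)\,dy
\]
is entire. With $\Phi=|\xi|^2/2-\psi$ and $\partial_z=\frac12(\partial_x+i\partial_\xi)$, we have
\begin{equation}\label{e:iota}
\iota_\psi(z)=(y(z),\eta(z)):=(z+2\partial_z\Phi,\,-2i\partial_z\Phi).
\end{equation}

\begin{proposition}\label{p:garding}
There are $\e_0,h_0,C>0$ such that, if $\|\psi\|_{C^2}\leq\e_0$ and $h\leq h_0$, then
\begin{gather}
e^{\psi/h}|Su|\leq Ch^{-n/2}\E_\psi(u)^{1/2}\quad\text{on }\R^{2n},\label{e:point}\\
\Re\E_\psi(h^2Lu,u)\geq\int\theta\,\Re(g^*\circ\iota_\psi)\,e^{2\psi/h}|Su|^2-Ch\,\E_\psi(u).\label{e:garding}
\end{gather}
\end{proposition}

\begin{proof}
Write $\E=\E_\psi(u)$, $f=\chi\m u$ and $G=e^{\psi/h}|Su|=e^{-\Phi/h}|Bf|$. We have $\|u\|\leq e^{\e_0/h}\E^{1/2}$. We will meet errors of size $e^{-c/h}\|u\|$, with $c$ independent of $\e_0$ once $\e_0$ is small. Taking $\e_0<c/4$, they are $O(h)\E^{1/2}$, even after multiplication by $e^{\psi/h}$.

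\smallskip

\emph{First step: moments.} Set $M_\alpha(z)=e^{-\Phi(z)/h}B\big((\cdot-y(z))^\alpha f\big)(z)$. Fix $z_0$, let $y_0=y(z_0)$, and consider the entire function
\[
H(z)=e^{((z-y_0)^2-(z_0-y_0)^2)/2h-\Phi(z_0)/h}\,Bf(z).
\]
Differentiating under the integral gives $M_\alpha(z_0)=(h\partial_z)^\alpha H(z_0)$. Since $z_0-y_0=-2\partial_z\Phi(z_0)$, Taylor's formula for $\Phi$ gives $|H(z)|\leq e^{C|z-z_0|^2/h}G(z)$.

We apply Cauchy's inequalities on the ball with centre $z_0$ and radius $\sqrt{h(|\alpha|+1)}$. They bound $|M_\alpha(z_0)|$ by $C(C\sqrt{h|\alpha|})^{|\alpha|}$ times the mean of $G$ on this ball. For $\alpha=0$, this yields \eqref{e:point}. In general, Young's inequality yields
\begin{equation}\label{e:moments}
\|M_\alpha\|_{L^2}\leq C\big(C\sqrt{h|\alpha|}\big)^{|\alpha|}\,\E^{1/2}.
\end{equation}

\emph{Second step: the support of $\theta$.} Let $P=h^2\m L\m^{-1}$. On $\supp\theta$, we have $S(h^2Lu)=\mathcal T(Pf)+O(e^{-c/h})\|u\|$, because $[P,\chi]$ is supported away from $\pi(\supp\theta)$. Integrating by parts,
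\[
B(Pf)(z)=B\big(a(\cdot\,;z)f\big)(z),\qquad a(y;z)=g^*(y,i(z-y))+O(h).
\]
For $z\in\supp\theta$, the function $a(\cdot\,;z)$ is bounded on $\supp\chi$. It is holomorphic and bounded on a complex ball of fixed radius around $x$, and $|y(z)-x|\leq C\e_0$.

Expand $a(\cdot\,;z)$ at $y(z)$ up to order $J=\lfloor\delta/h\rfloor$, where $\delta>0$ is small. The coefficients satisfy $|a_\alpha(z)|\leq C^{|\alpha|+1}$. The remainder is at most $C(C|y-y(z)|)^J$ on all of $\supp\chi$: near $y(z)$ this follows from Cauchy's inequalities, and elsewhere from bounding $a$ and each Taylor term separately. Moreover, if $\delta$ and $\e_0$ are small,
\[
\sup_{y\in\R^n}\,(C|y-y(z)|)^Je^{-|x-y|^2/2h}\leq\big(C'(\sqrt\delta+\e_0)\big)^J\leq e^{-J}.
\]
So the remainder contributes $O(e^{-\delta/2h})\|u\|$ to $\mathcal T(Pf)$.

By \eqref{e:moments}, the terms $a_\alpha M_\alpha$ with $2\leq|\alpha|<J$ have total $L^2$ norm at most
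\[
C\sum_{2\leq k<J}(C\sqrt{hk})^k\,\E^{1/2}\leq Ch\,\E^{1/2},
\]
again for small $\delta$. For $|\alpha|=1$, we have $M_\alpha\overline{M_0}=h\partial_z^\alpha(G^2)$, and $\theta a_\alpha$ is bounded in $C^1$. Hence $\int\theta a_\alpha M_\alpha\overline{M_0}=O(h)\E$. Finally, $a_0=g^*\circ\iota_\psi+O(h)$ by \eqref{e:iota}. Therefore
\begin{equation}\label{e:inner}
\int\theta e^{2\psi/h}S(h^2Lu)\overline{Su}=\int\theta\,(g^*\circ\iota_\psi)\,G^2+O(h)\E .
\end{equation}

\emph{Third step: the rest.} Let $A=1-S^*\theta S$, so that $0\leq A\leq1$. Since $\psi=0$ where $\theta\neq1$, the quantity $\E_\psi(h^2Lu,u)$ is the sum of \eqref{e:inner} and $\langle h^2Lu,Au\rangle$. It remains to prove that $\Re\langle h^2Lu,Au\rangle\geq-Ch\E$.

The operator $\mathcal T^*\theta\mathcal T$ is a semiclassical pseudodifferential operator whose symbol is bounded in the Schwartz space (see \cite[Chapter 13]{Zwo12}). Hence $hX_j^*[hX_j,A]=O(h)$ on $L^2$, and for every $v$,
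\begin{equation}\label{e:outer}
\Re\langle h^2Lv,Av\rangle=\sum_j\langle hX_jv,AhX_jv\rangle+O(h)\|v\|^2\geq-Ch\|v\|^2 .
\end{equation}
Split $u=u'+u''$ with $u'=S^*\mathbf 1_KSu=\int_KSu(\rho)e_\rho\,d\rho$. Since $0\leq S^*\mathbf 1_KS\leq1$,
\[
\|u''\|^2\leq\|u\|^2-\int_K|Su|^2\leq\E .
\]
For $\rho\in K$, both $e_\rho$ and $Le_\rho$ are beams centred at $\rho$, up to powers of $h$. Since $\|Av\|^2\leq\langle Av,v\rangle$ and $\theta=1$ near $K$, Lemma \ref{l:beam} shows that $\|Ae_\rho\|$ and $\|ALe_\rho\|$ are $O(e^{-c/h})$, uniformly on $K$. The same holds for $\|LAe_\rho\|\leq\|Ae_\rho\|^{1/2}\|L^2Ae_\rho\|^{1/2}$, the last factor being $O(h^{-C})$. Thus $\|ALu'\|+\|LAu'\|\leq Ce^{-c/h}\|u\|$. We conclude with \eqref{e:outer} for $v=u''$ and the identity
\[
\langle Lu,Au\rangle=\langle Lu'',Au''\rangle+\langle ALu',u''\rangle+\langle u,LAu'\rangle .\qedhere
\]
\end{proof}

Let now $u(t)$ solve the heat equation, and let $\psi$ depend smoothly on $t$, with $\supp\psi\subset K$ and $\|\psi\|_{C^2}\leq\e_0$ at each time. Outside $K$ we have $g^*\circ\iota_\psi=g^*\geq0$. So \eqref{e:garding} gives
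\begin{equation}\label{e:evol}
\frac d{dt}\E_{\psi}(u)\leq\Big(2\Gamma+\frac Ch\Big)\E_{\psi}(u),\qquad
\Gamma=\sup_K\Big(\frac{\partial_t\psi}h-\frac{\Re(g^*\circ\iota_\psi)}{h^2}\Big)_+ .
\end{equation}

\section{Weights adapted to spiraling geodesics}\label{s:weights}

\subsection{Spiraling around abnormal extremals}

In the next lemma, $M$ is an open subset of a Euclidean space, and H\"ormander's condition is not required.

\begin{lemma}\label{l:spiral}
Let $\rho_0\in\Sigma$ and $0<\ell<\ell'$. Let $\mathcal O\Subset T^*M$ be an open set containing all abnormal extremals of duration $\ell'$ issued from $\rho_0$. Then there is $F\in C_c^\infty(\mathcal O)$ such that
\begin{equation}\label{e:slow}
F\leq0,\qquad F(\rho_0)<-\ell,\qquad \sum_j\{p_j,F\}^2\leq1+Cg^* .
\end{equation}
For small $s>0$, it satisfies $\Re(g^*\circ\iota_{sF})\geq-s^2-Cs^3$.
\end{lemma}

A normal geodesic with unit speed solves $\dot\rho=\sum_jp_j\vec p_j/\sqrt{g^*}$, and $g^*$ is constant along it. So \eqref{e:slow} says that geodesics starting close to $\rho_0$ need a time at least $\ell$ to leave $\mathcal O$.

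\begin{proof}
For $\e>0$, consider the Riemannian distance $d_\e$ on $T^*M$ whose cometric is
\[
|dF|_\e^2=\e^2|\nabla F|^2+(1+g^*/\e^2)^{-1}\sum_j\{p_j,F\}^2 .
\]
We claim that $d_\e(\rho_0,T^*M\setminus\mathcal O)\geq\ell'$ for small $\e$. Otherwise, along a sequence $\e\to0$, there are curves $\rho_\e:[0,\ell']\to\overline{\mathcal O}$ from $\rho_0$ to $\partial\mathcal O$ with
\[
\dot\rho_\e=\sum_ju_j^\e\,\vec p_j(\rho_\e)+O(\e),\qquad |u^\e|\leq(1+g^*(\rho_\e)/\e^2)^{-1/2}.
\]
After extraction, $\rho_\e\to\rho$ uniformly and $u^\e\to u$ weakly in $L^2$. Then $\dot\rho=\sum u_j\vec p_j(\rho)$ with $|u|\leq1$. On the open set of times where $g^*(\rho)>0$, we have $u=0$, so $\rho$ is locally constant there. As $g^*(\rho_0)=0$, this set is empty. Hence $\rho$ is an abnormal extremal reaching $\partial\mathcal O$, a contradiction.

Fix such an $\e$, and $\ell''\in(\ell,\ell')$. The function $-(\ell''-d_\e(\rho_0,\cdot))_+$ is $1$-Lipschitz for $d_\e$ and compactly supported in $\mathcal O$. Mollifying it and multiplying by a constant slightly less than $1$, we obtain $F$ satisfying \eqref{e:slow}.

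Finally, write $p\circ\iota_{sF}=p'+ip''$ with $p',p''$ real. Then $p'=p+O(s)$ and $p''_j=s\{p_j,F\}+O(s^2)$. By \eqref{e:slow}, $|p''|^2\leq s^2+Cs^2|p'|^2+Cs^3$. Since $\Re(g^*\circ\iota_{sF})=|p'|^2-|p''|^2$, the last assertion follows.
\end{proof}

\subsection{Exact weights near a regular covector}\label{s:exact}

Near a regular covector $\rho_0\in T^*U$, the loss $s^2$ can be removed. The form $\sigma|_\Sigma$ has constant rank there. By the relative Darboux theorem, there are a ball $\mathcal B\subset\R^{2n}$ centred at $0$, a linear subspace $V\subset\R^{2n}$ and an analytic symplectic embedding $\Theta:\mathcal B\to T^*U$ such that
\[
\Theta(0)=\rho_0,\qquad \Theta^{-1}(\Sigma)=V\cap\mathcal B .
\]
We refer to \cite[Chapter 2]{AG90}; the proof uses the Poincar\'e lemma and flows of vector fields, so it preserves analyticity.

Let $l:\R^{2n}\to\R^d$ be linear with kernel $V$. Since $dp(\rho_0)$ has rank $d$, we may shrink $\mathcal B$ so that
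\begin{equation}\label{e:factor}
p(\Theta(w))=b(w)\,l(w),
\end{equation}
where $b$ is an analytic $m\times d$ matrix, injective on $\overline{\mathcal B}$. In these coordinates, abnormal extremals move in $V$, parallel to $V\cap V^\sigma$. Functions on $\mathcal B$ are also viewed as functions on $T^*U$ through $\Theta$.

\begin{lemma}\label{l:exact}
Let $F\in C_c^\infty(\mathcal B)$ be real, with $\vec F$ tangent to $V$. For $|s|$ small, define $\kappa_s:\R^{2n}\to\C^{2n}$ by
\[
\kappa_s(\Theta(w))=\Theta(w-is\vec F(w)),\qquad \kappa_s={\rm Id}\ \text{ outside }\supp F .
\]
Write $\kappa_s=(y_s,\eta_s)$ and $z_s=y_s-i\eta_s$. Then $z_s:\R^{2n}\to\C^n$ is a diffeomorphism. There are real functions $\psi_s$, supported in $\supp F$ and smooth in all variables, such that $\psi_0=0$ and
\begin{equation}\label{e:exact}
\iota_{\psi_s}\circ z_s=\kappa_s,\qquad(\partial_s\psi_s)\circ z_s=F,\qquad\Re(g^*\circ\kappa_s)\geq\tfrac12g^* .
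\end{equation}
Moreover, with $\Phi_s=|\xi|^2/2-\psi_s$, and differentials taken in $(s,\rho)$,
\begin{equation}\label{e:dPhi}
d\big(\Phi_s\circ z_s\big)=\Re(i\eta_s\cdot dz_s)-F\,ds .
\end{equation}
\end{lemma}

\begin{proof}
The map $z_s$ is a small compactly supported perturbation of $(x,\xi)\mapsto x-i\xi$, so it is a diffeomorphism.

On $\C^{2n}$, with $z=y-i\eta$, we have $d\Re(i\eta\cdot dz)=-\Im\sigma$. The holomorphic extension of $\Theta$ preserves $\sigma$. The pull-back of $\Im\sigma$ by $(s,x,\xi)\mapsto(x-is\partial_\xi F,\xi+is\partial_xF)$ is $d(s\,dF)=ds\wedge dF$. Hence the right-hand side of \eqref{e:dPhi} is closed. Its restriction to $s=0$ is $\xi\cdot d\xi$. So \eqref{e:dPhi} defines $\Phi_s$, with $\Phi_0=|\xi|^2/2$.

Read in the coordinates $(s,z)$, formula \eqref{e:dPhi} says that $2\partial_z\Phi_s=i\eta_s$ and $\partial_s\Phi_s=-F$ at the point $z_s(\rho)$. By \eqref{e:iota}, these are the first two identities of \eqref{e:exact}. The second one shows that $\psi_s$ vanishes outside $\supp F$.

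Since $l(\vec F)$ vanishes on $V$, we have $|l(\vec F(w))|\leq C|l(w)|$. Then \eqref{e:factor} gives $|p\circ\kappa_s-p|\leq C|s|\,|p|$, which implies the inequality in \eqref{e:exact}.
\end{proof}

\section{Proofs}\label{s:proofs}

Given $\rho_0=(x_0,\xi_0)\in\Sigma$, we use the initial datum defined in a chart by
\[
v_h(y)=h^{-n/4}b(y)\,e^{i\xi_0\cdot(y-x_0)/h-|y-x_0|^2/2h},
\]
where $b$ is a cutoff equal to $1$ near $x_0$. Its norm tends to a positive constant. Since $p(\rho_0)=0$, we have $\|X_jv_h\|\leq Ch^{-1/2}$. Jensen's inequality for the spectral measure of $v_h$ then gives
\begin{equation}\label{e:lower}
\|e^{-TL}v_h\|\geq c\,e^{-CT/h}.
\end{equation}

\subsection{Proof of Theorem \ref{t:sympl}}

Let $\rho_0$ be the symplectic covector, and take a chart $U\subset M\setminus\omega$ around $\pi(\rho_0)$. In Section \ref{s:exact}, we now have $\R^{2n}=V\oplus V^\sigma$. For $w=w'+w''$ in this splitting, set $F(w)=-\zeta'(w')\zeta''(w'')$, where $\zeta',\zeta''\geq0$ have small supports and equal $1$ near $0$. Near $V$, the function $F$ depends only on $w'$, so $\vec F$ is tangent to $V$.

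Take $K=\supp F$ and $\psi=\psi_s$, where $s>0$ is fixed and so small that $\|\psi\|_{C^2}\leq\e_0$. By \eqref{e:exact}, we have $\psi\leq0$ everywhere, $\psi=-s$ near $\rho_0$, and $\Gamma=0$ in \eqref{e:evol}. Lemma \ref{l:beam} gives $\E_\psi(v_h)\leq Ce^{-c/h}$. Hence
\[
\|e^{-tL}v_h\|_\omega^2\leq\E_\psi(e^{-tL}v_h)\leq Ce^{(Ct-c)/h}.
\]
Comparing with \eqref{e:lower} and letting $h\to0$, we get $C_T(\omega)=\infty$ for all small $T$. \qed

\subsection{Proof of Theorem \ref{t:main}(ii)}

Constant solutions show that $C_T(\omega)\geq1$ for $T\leq1$. It is therefore enough to fix $\rho_0\in\Sigma$ and $0<\ell<\ell'<\dab(\rho_0,\overline\omega)$, and to prove that the lower limit is at least $\ell^2/4$.

Let $\mathcal R$ be the union of the abnormal extremals of duration $\ell'$ issued from $\rho_0$. It is bounded by Gronwall's lemma, and closed by weak compactness of the controls. It does not meet $\pi^{-1}(\overline\omega)$.

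\paragraph{First step: reduction to a single chart.} Embed $M$ analytically in some $\R^{n'}$ \cite{Mor58}. Let $\varpi:\widetilde M\to M$ be a tubular neighborhood, identified with a disc bundle in the normal bundle, and let $\nu$ be the distance to $M$. Give $\widetilde M$ the product of $\mu$ and of the Euclidean volume of the fibres.

Let $\widetilde X_j$ be the horizontal lift of $X_j$ for the normal connection. Its flow covers that of $X_j$ and acts by linear isometries between fibres. So $\widetilde X_j\nu^2=0$ and ${\rm div}\widetilde X_j=({\rm div}X_j)\circ\varpi$. Let $\zeta$ be a cutoff with small support, equal to $1$ near $0$. Then
\[
\widetilde u(t)=h^{-(n'-n)/4}\zeta(\nu^2)e^{-\nu^2/2h}\,(e^{-tL}v_h)\circ\varpi
\]
is a compactly supported solution of the heat equation for $\sum\widetilde X_j^*\widetilde X_j$. Its norm on $\varpi^{-1}(\omega)$ is at least $c\|e^{-tL}v_h\|_\omega$.

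Embed $T^*M$ in $T^*\widetilde M$ by $\xi\mapsto\xi\circ d\varpi$. This embedding respects the functions $p_j$ and their Hamiltonian flows. Hence the abnormal extremals issued from $\rho_0$ are the same for both structures. Also, $\widetilde u(0)$ is a beam centred at $\rho_0$.

\paragraph{Second step: conclusion.} We apply Section \ref{s:energy} to $\widetilde M$, with the chart $U=\widetilde M\setminus\varpi^{-1}(\overline\omega)$. Lemma \ref{l:spiral}, with a neighborhood $\mathcal O\Subset T^*U$ of $\mathcal R$, provides $F$. For small $T$, take
\[
K=\supp F,\qquad h=T^{3/2},\qquad s=\frac{\ell h}{2T},\qquad\psi=sF .
\]
Lemma \ref{l:beam} with $\V=\{F<-\ell\}$ gives
\[
\E_\psi(\widetilde u(0))\leq Ce^{-2s\ell/h}+Ce^{-c/h}\leq Ce^{-\ell^2/T}.
\]
In \eqref{e:evol} we have $\Gamma\leq(s^2+Cs^3)/h^2$, so that $(2\Gamma+C/h)T\leq\ell^2/(2T)+CT^{-1/2}$. Therefore
\[
\|e^{-tL}v_h\|_\omega\leq C\exp\Big(-\frac{\ell^2}{4T}+CT^{-1/2}\Big),\qquad0\leq t\leq T .
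\]
Together with \eqref{e:lower}, this gives $T\log C_T(\omega)\geq\ell^2/4-CT^{1/2}$. \qed

\subsection{Proof of Theorem \ref{t:main}(i)}\label{s:suff}

We use the two-constants theorem in the following form. Let $\Omega\subset\C$ be a bounded domain, $I\subset\Omega$ a non-trivial closed segment and $\Omega'\Subset\Omega$. Then there is $\beta\in(0,1]$ such that every subharmonic function $\phi\leq0$ on $\Omega$ satisfies $\sup_{\Omega'}\phi\leq\beta\sup_I\phi$.

Assume that \eqref{e:LR} fails. Enlarging $\lambda_k$ if necessary, we find sequences such that
\begin{equation}\label{e:seq}
\lambda_k\to\infty,\qquad u_k\in E_{\lambda_k},\qquad\|u_k\|=1,\qquad\|u_k\|_\omega\leq e^{-k\sqrt{\lambda_k}} .
\end{equation}
We often drop the index $k$. Take finitely many smooth functions $\chi_i$, each supported in a chart, with $\sum\chi_i^2=1$. Set $f_i=\chi_i\m u$. With the unitary Fourier transform, $\sum_i\int|\hat f_i|^2=1$. We will contradict this by splitting frequencies into three ranges.

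\paragraph{First step: very high frequencies.} Suppose that the Goh matrix vanishes at some $\rho\in\Sigma$. By regularity it vanishes on $\Sigma$ near $\rho$, so each $\{p_i,p_j\}$ is locally a combination of $p_1,\dots,p_m$. All iterated brackets then vanish at $\rho$, against H\"ormander's condition.

So the step is at most $2$, and $\|u\|_{H^{1/2}}^2\leq C(\langle Lu,u\rangle+\|u\|^2)\leq C\lambda$ by \cite{RS76}. We can therefore fix $\Lambda_1$ such that, for all $k$,
\begin{equation}\label{e:high}
\sum_i\int_{|\eta|\geq\Lambda_1\lambda}|\hat f_i|^2\leq\frac12 .
\end{equation}
From now on, constants may depend on $\Lambda_1$.

\paragraph{Second step: negligible covectors.} Let $\rho\in T^*M$, and define $S$ in a chart with $\chi=1$ near $\pi(\rho)$. We call $\rho$ \emph{negligible} if it has a bounded neighborhood $\V$ with the following property. For every $A>0$, there is $\Lambda$ such that, for large $k$,
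\begin{equation}\label{e:negl}
\sup_\V|Su_k|\leq e^{-A\sqrt{\lambda_k}}\qquad\text{whenever }\ \Lambda\sqrt{\lambda_k}\leq h^{-1}\leq\Lambda_1\lambda_k .
\end{equation}
This does not depend on the chart or on $\chi$. Indeed, for another choice $S'$ we have $S'u(\rho')=\langle u,e'_{\rho'}\rangle$, where $h^{n/2}e'_{\rho'}$ is a beam centred at $\rho'$. Writing this scalar product as $\E_0(u,e'_{\rho'})$ and using Lemma \ref{l:beam}, we get, for $\rho'$ near $\rho$,
\[
|S'u(\rho')|\leq Ch^{-n/2}\sup_\V|Su|+Ce^{-c/h}.
\]
Covectors above $\omega$ are negligible, since $|Su|\leq Ch^{-n/2}\|u\|_\omega+Ce^{-c/h}$ near each of them.

\smallskip

\emph{Claim.} Let $\Theta,\mathcal B,V$ be as in Section \ref{s:exact}. Let $w_1,w_2\in V\cap\frac1{16}\mathcal B$ be such that $e=w_2-w_1$ lies in $V\cap V^\sigma$. If $\Theta(w_1)$ is negligible, so is $\Theta(w_2)$.

\begin{proof}
Let $a$ be the linear function with $\vec a=e$. It vanishes on $V$, because $e\in V^\sigma$. Set $F=\zeta a$, where $\zeta\in C_c^\infty(\mathcal B)$ equals $1$ on $\frac12\mathcal B$. On $V$ we have $\vec F=\zeta e\in V$, so Lemma \ref{l:exact} applies. By \eqref{e:factor}, $|F|\leq C\sqrt{g^*}$.

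Take $K=\supp F$, and $s_0\leq1$ so small that $\|\psi_s\|_{C^2}\leq\e_0$ for $|s|\leq s_0$. Let $t_0=\lambda^{-1/2}$. We apply \eqref{e:evol} on $[0,t_0]$ to the solution $e^{(t_0-t)L}u$ and the weight $\psi_{st/t_0}$. By \eqref{e:exact},
\[
\Gamma\leq\sup\Big(\frac{C\sqrt{g^*}}{t_0h}-\frac{g^*}{2h^2}\Big)\leq\frac{C'}{t_0^2}=C'\lambda .
\]
The initial energy is $\|e^{t_0L}u\|^2\leq e^{2\sqrt\lambda}$. For $h^{-1}\leq\Lambda_1\lambda$, we thus get $\E_{\psi_s}(u)\leq e^{C\sqrt\lambda}$. With $f=\chi\m u$, \eqref{e:point} becomes
\begin{equation}\label{e:ext}
e^{-\Phi_s(z)/h}|Bf(z)|\leq e^{C\sqrt\lambda},\qquad z\in\C^n,\ |s|\leq s_0 .
\end{equation}

Fix $w$ close to $w_1$, not necessarily in $V$. Let $\tau=t-is$ range over the rectangle $|t|<2$, $|s|<s_0$. Since $w+te\in\frac12\mathcal B$,
\[
(y(\tau),\eta(\tau)):=\kappa_s(\Theta(w+te))=\Theta(w+\tau e)
\]
is holomorphic in $\tau$, and so is $z(\tau)=y(\tau)-i\eta(\tau)$. Also $F(w+te)=a(w)$ is constant, because $e\in V$. By \eqref{e:dPhi}, the function $\tau\mapsto\Phi_s(z(\tau))$ has differential $\Re(i\eta(\tau)\cdot z'(\tau)\,d\tau)-a(w)\,ds$. It is therefore harmonic, and
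\[
\phi(\tau)=\log|Bf(z(\tau))|-\Phi_s(z(\tau))/h
\]
is subharmonic.

By \eqref{e:ext}, $\phi\leq C\sqrt\lambda$. For real $t$, we have $\phi(t)=\log|Su(\Theta(w+te))|$. By \eqref{e:negl} at $\Theta(w_1)$, this is at most $-A\sqrt\lambda$ on a fixed segment around $0$, for all $w$ in a fixed neighborhood of $w_1$. The two-constants theorem at $\tau=1$ gives
\[
\log|Su(\Theta(w+e))|\leq(C-\beta A)\sqrt\lambda ,
\]
where $C$ and $\beta$ do not depend on $A$. This proves the Claim.
\end{proof}

Along an abnormal extremal, being negligible is therefore a locally constant property. By (ACC), every point of $\Sigma$ is negligible.

\paragraph{Third step: intermediate frequencies.} Fix $i$, and take $K=\supp\chi_i\times\{\frac12\leq|\xi|\leq3\}$ in Section \ref{s:energy}. Cover $K\cap\Sigma$ by finitely many open sets $\V$ as in \eqref{e:negl}. On the rest of $K$ we have $g^*\geq c$, and we use \eqref{e:garding} with $\psi=0$. For $\Lambda$ large, $k$ large and $\Lambda\sqrt\lambda\leq h^{-1}\leq\Lambda_1\lambda$, we obtain
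\[
\int_K|Su|^2\leq C\big(e^{-2\sqrt\lambda}+h^2\lambda+h\big),
\]
with $C$ independent of $\Lambda$. Plancherel's formula gives $\|\mathcal Tf_i-\chi_i(x)Su\|_{L^2}\leq C\sqrt h$ and
\[
\int|\mathcal Tf_i(x,\xi)|^2dx=(\pi h)^{-n/2}\int e^{-|\xi-h\eta|^2/h}|\hat f_i(\eta)|^2d\eta .
\]
Integrating over $\frac12\leq|\xi|\leq3$, we deduce that
\[
\int_{1\leq h|\eta|\leq2}|\hat f_i|^2\leq C\int_K|Su|^2+Ch .
\]
We sum over the $O(\log\lambda)$ values $h^{-1}=2^j\Lambda\sqrt\lambda\leq\Lambda_1\lambda$, $j\geq0$. This gives
\begin{equation}\label{e:mid}
\limsup_{k\to\infty}\ \sum_i\int_{\Lambda\sqrt\lambda\leq|\eta|\leq\Lambda_1\lambda}|\hat f_i|^2\leq\frac C{\Lambda^2}\leq\frac14,
\end{equation}
for a suitable fixed $\Lambda$.

\paragraph{Fourth step: low frequencies.} The following lemma is proved in Appendix \ref{a:low}.

\begin{lemma}\label{l:low}
Under \eqref{e:seq}, for all $\Lambda$ and $i$, we have $\int_{|\eta|\leq\Lambda\sqrt{\lambda}}|\hat f_i|^2\to0$ as $k\to\infty$.
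\end{lemma}

With \eqref{e:high} and \eqref{e:mid}, it contradicts $\sum_i\int|\hat f_i|^2=1$. Hence \eqref{e:LR} holds, and \eqref{e:cost} follows. \qed

\subsection{Proof of Corollary \ref{c:dicho}}

Theorem \ref{t:sympl} shows that (b) implies (a). Assume that (b) fails, and let $\rho\in\Sigma$ lie above $q$. In the coordinates of Section \ref{s:exact} at $\rho$, there is a non-zero $e\in V\cap V^\sigma$. The space $(T_\rho\Sigma)^\sigma$ has dimension $d$ and projects onto $\mathcal D_q$, which has the same dimension. So $e$ projects to a non-zero vector of $T_qM$.

The lines with direction $e$ therefore join all covectors of $\Sigma$ close to $\rho$ to points above the complement of a fixed neighborhood of $q$. By homogeneity and compactness, $\omega=M\setminus\overline W$ satisfies (ACC) for a small neighborhood $W$ of $q$. By Theorem \ref{t:main}(i), (a) fails. \qed

\subsection{Proof of Theorem \ref{t:step}}

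Let $\mathfrak g$ be the free nilpotent Lie algebra of step $r+1$ with generators $Y_1,Y_2$, and let $G$ be the associated simply connected group. Let $\Gamma_0$ be the lattice generated by $\exp Y_1$ and $\exp Y_2$. On $M=\Gamma_0\backslash G$, take
\[
X_1=Z:=Y_1+\sqrt2\,Y_2,\qquad X_{j+2}=\ad_Z^jY_2\quad(0\leq j\leq r).
\]
The pair $Z,Y_2$ also generates $\mathfrak g$ freely. Grading by the degree in $Y_2$ gives $\mathfrak g=\R Z\oplus\mathfrak g^1\oplus\dots\oplus\mathfrak g^r$, where $\mathfrak g^1={\rm Span}(X_2,\dots,X_{r+2})$ and $\mathfrak g^r\ni\ad_{Y_2}^rZ\neq0$. The subalgebra generated by $\mathfrak g^1$ is stable under $\ad_Z$, so it equals $\mathfrak g^1\oplus\dots\oplus\mathfrak g^r$. Hence the step is exactly $r$.

A nilflow is minimal if the induced flow on the torus $\Gamma_0[G,G]\backslash G$ is minimal \cite{AGH63}. Here the induced flow has slope $\sqrt2$, so every orbit of $Z$ is dense.

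Let $R_\tau u=u\circ e^{\tau Z}$, which is a unitary group. The field $X_j^\tau:=R_\tau X_jR_{-\tau}=e^{\tau\ad_Z}X_j$ is a combination of $X_1,\dots,X_{r+2}$ with coefficients polynomial in $\tau$. Let $u\in E_\lambda$ with $\|u\|=1$, and let $t_0=\lambda^{-1/2}$. For real $\tau$, the function $w(t)=R_{\tau t/t_0}e^{(t_0-t)L}u$ solves
\[
\partial_tw=\sum_j\big(X_j^{\tau t/t_0}\big)^2w+\frac\tau{t_0}Zw,\qquad w(0)=e^{t_0L}u .
\]
This equation makes sense for complex $\tau$. If $|\tau|<\tau_0$, with $\tau_0\leq1$ small and independent of $\lambda$, the real part of the associated form is at least
\[
\frac12\sum_j\|X_jw\|^2-\sqrt\lambda\,\|Zw\|\|w\|\geq\frac14\sum_j\|X_jw\|^2-\lambda\|w\|^2 .
\]
By Lions' theorem on coercive parabolic problems, there is a unique variational solution, and $\|w(t_0)\|\leq e^{\lambda t_0}\|w(0)\|\leq e^{2\sqrt\lambda}$. It depends holomorphically on $\tau$, since it is obtained by inverting a holomorphic family of isomorphisms. Thus $\tau\mapsto R_\tau u$ extends holomorphically to $|\tau|<\tau_0$. By the group law, it extends to $|\Im\tau|<\tau_0$, with norm at most $e^{2\sqrt\lambda}$.

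Let $\omega'\Subset\omega$ be open and non-empty. The function $\log\|R_\tau u\|_{\omega'}$ is subharmonic, and it is at most $\log\|u\|_\omega$ for small real $\tau$. By minimality, finitely many sets $e^{\tau_iZ}(\omega')$ cover $M$. The two-constants theorem at the points $\tau_i$ gives $1\leq Ce^{2\sqrt\lambda}\|u\|_\omega^\beta$, which implies \eqref{e:LR}. \qed

\appendix

\section{Proof of Lemma \ref{l:low}}\label{a:low}

Set $N=N_k=\lceil\sqrt{\lambda_k}\rceil$. We call a numerical sequence $(c_k)$ \emph{small} if $|c_k|^{1/N}\to0$.

The function $v_k(t)=\cosh(t\sqrt L)u_k$ solves $Qv_k=0$ on $\R\times M$, where $Q=-\partial_t^2+L$. It is entire in $t$, with $\|v_k(t)\|\leq e^{N|t|}$. Let $\omega'\Subset\omega$ be open and non-empty. Finite speed of propagation for $\cos(t\sqrt L)$ \cite{Mel86} gives $\|v_k(it)\|_{\omega'}\leq\|u_k\|_\omega$ for real $t$ close to $0$. By the two-constants theorem, $\|v_k\|_{L^2((-1,1)\times\omega')}$ is small.

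A sequence $(\phi_k)$ of smooth functions supported in a fixed compact set is called \emph{admissible} if, locally in analytic coordinates, for each multi-index $\gamma$ there is $C$ such that
\begin{equation}\label{e:adm}
|\partial^{\alpha+\gamma}\phi_k|\leq C^NN^{|\alpha|}\qquad\text{for }|\alpha|\leq N .
\end{equation}
These bounds are preserved by products and derivatives. They hold for holomorphic functions bounded by $C^N$ on a fixed complex neighborhood. They do not depend on the coordinates: the Taylor polynomials of degree $N$ are bounded by $C^N$ on unit complex balls, and Cauchy's inequalities can be applied after composition. Admissible cutoffs and partitions of unity exist \cite[Section 1.4]{Hor}.

Let $\Omega\subset\R\times M$ be the largest open set such that $\int v_k\phi_k$ is small for all admissible sequences supported in $\Omega$. It contains $(-1,1)\times\omega'$. Let $\mathcal Z$ be its complement.

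\smallskip

\emph{Claim.} If the restriction to $\mathcal Z$ of a smooth real function $\varrho$ has a local minimum at $q\in\mathcal Z$, then $\partial_t\varrho(q)=X_1\varrho(q)=\dots=X_m\varrho(q)=0$.

\begin{proof}
Otherwise $d\varrho(q)$ is non-characteristic for $Q$. We can choose analytic coordinates $x=(x_0,x')\in\R\times\R^n$, centred at $q$, such that $dx_0=d\varrho$ at $q$ and $\mathcal Z\subset\{x_0\geq|x'|^2\}$ near $q$. Let $Q'$ be the transpose of $Q$ in these coordinates, and let $q_0\neq0$ be its coefficient of $\partial_0^2$. By the linear Cauchy--Kovalevskaya theorem, for $\eta\in\R^n$ the problem
\[
Q'e_\eta=0,\qquad e_\eta=0\ \text{ and }\ q_0\,\partial_0e_\eta=-e^{i\eta\cdot x'}\ \text{ on }\{x_0=\varsigma\}
\]
has a solution $e_\eta(x,\varsigma)$. It is holomorphic and bounded by $Ce^{C|\eta|}$ on a complex neighborhood of $(0,0)$ which does not depend on $\eta$.

Let $\delta$ be small, and let $(\phi_k)$ be admissible and supported in $\{|x'|<\delta,\ |x_0|<\delta^2\}$. Write $\hat\phi_k(x_0,\eta)$ for the Fourier transform in $x'$. For $R>1$, let $\phi_k^R$ be obtained from $\phi_k$ by keeping only the frequencies $|\eta|\leq RN$. By \eqref{e:adm}, $\|\phi_k-\phi_k^R\|_{L^2}\leq(C/R)^N$, with $C$ independent of $R$. On $W=\{|x'|<3\delta,\ |x_0|<2\delta^2\}$, set
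\[
g_k(x)=(2\pi)^{-n/2}\int_0^{3\delta^2}\!\!\int_{|\eta|\leq RN}\hat\phi_k(x_0+\tau,\eta)\,e_\eta(x,x_0+\tau)\,d\eta\,d\tau .
\]
By Duhamel's principle, $Q'g_k=\phi_k^R$ on $W$. Also $g_k=0$ for $x_0\geq\delta^2$, and $g_k$ satisfies \eqref{e:adm} with constants depending on $R$.

Let $(\zeta_k)$ be an admissible cutoff supported in $W$ and equal to $1$ on $\{|x'|\leq2\delta,\ |x_0|\leq\frac32\delta^2\}$. Since $Qv_k=0$,
\[
\int v_k\phi_k=\int v_k\zeta_k(\phi_k-\phi_k^R)-\int v_k\,[Q',\zeta_k]g_k .
\]
The sequence $[Q',\zeta_k]g_k$ is admissible and supported in $\{x_0<|x'|^2\}\cap W\subset\Omega$, so the last integral is small. Hence $\limsup|\int v_k\phi_k|^{1/N}\leq C/R$. Letting $R\to\infty$, we get $q\in\Omega$, a contradiction.
\end{proof}

Bony's theorem \cite[Th\'eor\`eme 2.1]{Bon69} states that a closed set is invariant under the flow of any smooth vector field annihilated by all its exterior conormals. By the Claim, it applies to $\mathcal Z$ and to $\partial_t,X_1,\dots,X_m$. By the Chow--Rashevskii theorem, these flows connect any two points of $\R\times M$. Since $\Omega\neq\emptyset$, we conclude that $\mathcal Z=\emptyset$.

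Let now $(\phi_k)$ be admissible in a chart of $M$, and set $\Psi_k(t)=\int v_k(t,y)\phi_k(y)\,dy$. This function is entire and bounded by $C^N$ for $|t|\leq2$. Let $\zeta_k\geq0$ be an admissible cutoff in $(-1,1)$, equal to $1$ on $[-\frac12,\frac12]$. Then $\zeta_k(t)\overline{\Psi_k(t)}\phi_k(y)$ is admissible, so $\int\zeta_k|\Psi_k|^2$ is small. Since $|\Psi_k'|\leq C^N$ on $[-1,1]$, the sequence $\Psi_k(0)=\int u_k\phi_k$ is small too.

We apply this to $\phi_k=\widetilde\zeta_ke^{-i\eta_k\cdot y}$. Here $\widetilde\zeta_k$ is an admissible cutoff equal to $1$ on $\supp\chi_i$, and $(\eta_k)$ is any sequence with $|\eta_k|\leq2\Lambda N$. We find that the supremum of $|\widehat{\widetilde\zeta_ku_k}|$ on $\{|\eta|\leq2\Lambda N\}$ is small. So the $L^2$ norm of this Fourier transform on the same ball tends to $0$. Finally, $f_i=(\chi_i\m)\widetilde\zeta_ku_k$, and the $L^1$ norm of $\widehat{\chi_i\m}$ on $\{|\eta|\geq\Lambda N\}$ tends to $0$. The lemma follows from Young's inequality. \qed

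\end{document}
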